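\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title{\textbf{A bumpy metrics theorem for singular minimal hypersurfaces in every dimension}}
\author{Claude}
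\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a closed manifold $N^{n+1}$, $n+1\geq 3$, we consider the minimal hypersurfaces, of any Morse index, which minimize area in some neighbourhood of their singular set. Nothing else is assumed about the singular set or the tangent cones. We prove a Lipschitz version of White's structure theorem for these hypersurfaces. We deduce that for a generic metric they are all non-degenerate, and all smooth if $n+1\leq 11$, and that for almost every metric there are only countably many of them. The main tool is a Harnack type inequality for two minimizers which are allowed to cross.
\end{abstract}

\section{Introduction}

The closed minimal hypersurfaces of $(N^{n+1},g)$ are the critical points of area, and one would like area to be a Morse function when $g$ is typical. For smooth hypersurfaces this follows from White's structure theorem.

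\begin{theorem}[\cite{W1}, \cite{W3}]\label{white}
For a $C^\infty$-generic metric on a closed manifold, no smooth, closed, embedded minimal hypersurface has a non-trivial Jacobi field. In particular, there are only countably many such hypersurfaces.
\end{theorem}

When $3\leq n+1\leq 7$, this theorem and Sharp's compactness theorem \cite{Sharp} underlie the results on density \cite{IMN}, equidistribution \cite{MNS} and multiplicity one \cite{Zhou}. In higher dimensions one has to allow singularities. Dey \cite{Dey} extended the compactness theorem to all dimensions, and pointed to the missing counterpart of White's theory as the obstacle to further progress. Li \cite{Li} later obtained infinitely many minimal hypersurfaces for generic metrics by an argument which avoids that theory.

In dimension $8$ the problem was solved by Li and Wang \cite{LW}, building on the work of Wang \cite{Wang} and Edelen \cite{E}. Carlotto, Li and Wang \cite{CLW} studied the non-persistence of strongly isolated singularities in any dimension. These papers rest on the asymptotics of Jacobi fields at an isolated conical point. No such description is available when $n+1\geq 9$: the singular set of a stable hypersurface \cite{S3}, and even of a minimizer \cite{Liu}, can be any closed subset of an $(n-7)$-plane. Homological minimizers are generically smooth for $n+1\leq 11$ (\cite{HS}, \cite{Sm}, \cite{CMS}, \cite{CMSW}); this is open for $n+1\geq 12$.

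Here we prove a bumpy metrics theorem in all dimensions, without first removing the singularities. Throughout, $N^{n+1}$ is closed and connected, $n+1\geq 3$, and minimal hypersurfaces are closed, connected and possibly singular (see Section \ref{prelim}).

\begin{definition}
A minimal hypersurface $M$ is \textit{admissible} if it is a minimizing boundary in some open neighbourhood of $\sing M$. It is \textit{non-degenerate} if $\reg M$ carries no non-trivial Jacobi field $v$ with $\int_{\reg M}(|\nabla v|^2+|v|^2)<\infty$.
\end{definition}

The neighbourhood may be arbitrarily small, and the index is not restricted. Every smooth minimal hypersurface is admissible. So is every locally minimizing one whose singular set is totally disconnected. So is every boundary which has the local min-max property enjoyed by smooth, non-degenerate minimal hypersurfaces (Proposition \ref{minmax}).

\begin{theorem}\label{generic}
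For a $C^\infty$-generic metric on $N$ the following hold.
\begin{itemize}
\item[(i)] Every admissible minimal hypersurface is non-degenerate.
\item[(ii)] Every admissible minimal hypersurface $M$ is smooth if $n+1\leq 11$. If $n+1\geq 12$, then $\dim_{\cH}\sing M\leq n-10-\epsilon_n$ for a dimensional constant $\epsilon_n>0$.
\item[(iii)] The set of admissible minimal hypersurfaces has Hausdorff dimension zero in the $\mathbf F$ metric. The set of all finite sums $\sum m_i\cH^n(M_i)$, with $m_i\in\mathbb N$ and $M_i$ admissible, also has Hausdorff dimension zero.
\end{itemize}
\end{theorem}

For countability in all dimensions we use the measure theoretic notion of genericity from \cite{HSY}.

\begin{theorem}\label{prevalent}
Let $g$ be any metric on $N$. For a prevalent, and hence dense, set of $f\in C^\infty(N)$, the metric $e^{2f}g$ has only countably many admissible minimal hypersurfaces, and they satisfy (ii) above. Moreover, they are isolated in the following sense. If $|M_k|\to|M|$ as varifolds and the $M_k$ are minimizing boundaries in a fixed neighbourhood of $\sing M$, then $M_k=M$ for large $k$.
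\end{theorem}

Both results come from a structure theorem which is valid for every metric. For an open set $U\subset N$, let $\cA_U$ be the space of all $(g,M)$ such that $M$ is a minimal hypersurface of $(N,g)$, $\sing M\subset U$, and $M$ is a minimizing boundary in $U$.

\begin{theorem}\label{structure}
Let $(g_0,M_0)\in\cA_U$. There are a closed neighbourhood $\cN\subset\cA_U$ of $(g_0,M_0)$, a non-empty open set $\Omega\Subset\reg M_0$, and linearly independent $f_1,\dots,f_m\in C^\infty(N)$ with the following properties. For any metric $g$ and $s\in\R^m$ put
$$f_s=\sum_i s_if_i,\qquad g^s=e^{2f_s/n}g,\qquad X_g=\{(s,M):(g^s,M)\in\cN\}.$$
\begin{itemize}
\item[(i)] The projection of $\cN$ to the space of metrics is proper. Every $M$ occurring in $\cN$ contains a normal graph $u_M$ over $\Omega$.
\item[(ii)] With the distance $|s-s'|+\|u_M-u_{M'}\|_{L^2(\Omega)}$, the space $X_g$ is compact and has a bi-Lipschitz embedding $y:X_g\to\R^m$.
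\item[(iii)] Suppose $\sing M_0\neq\emptyset$. There are $e\in\R^m\setminus\{0\}$, $c>0$ and open sets $W_1\Subset W_2\subset U$ such that the $f_i$ vanish on $W_2$, every $M$ occurring in $\cN$ has $\sing M\subset W_1$, and
$$y(s',M')-y(s,M)=te\quad\Longrightarrow\quad\dist(M\cap W_2,M'\cap W_2)\geq c|t|.$$
\end{itemize}
\end{theorem}

The point of (ii) is that the hypersurfaces over an $m$-parameter family of metrics depend on at most $m$ parameters. This replaces the Fredholm property, with index zero, in White's theorem.

We do not prove these theorems for all hypersurfaces of finite index. In particular, we do not know whether all the hypersurfaces of the Almgren-Pitts theory are admissible; see Remark \ref{limit}.

The difficulty is that two nearby minimal hypersurfaces usually cross. Their difference $w$ could then be much larger near the singular set than elsewhere, so that no Jacobi field is obtained in the limit. For disjoint hypersurfaces the Harnack inequality excludes this, as in \cite{S2} and \cite[Section 6]{Dey}. We show that $|w|$ behaves like a positive solution even when $w$ changes sign. Indeed, the union and the intersection of the two minimizers have corners along $\{w=0\}$. Rounding the corners saves area, and the saving cannot exceed the cost of a cut-off made far from the singular set. This bounds the measure $L|w|$, where $L$ is the Jacobi operator.

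The embedding $y$ is modelled on Minty's parametrization of monotone operators \cite{Minty}. Measure theoretic genericity was used for Plateau's problem by Morgan \cite{Mo}. The regularity statement in Theorem \ref{generic} is obtained by combining Theorem \ref{structure} with the theorem of Chodosh, Mantoulidis, Schulze and Wang \cite{CMSW} on disjoint minimizers; the other statements do not use their result.

\section{Notations and Preliminaries}\label{prelim}

\subsection{Notations}
\[
\begin{array}{ll}
\cG & \text{the space of smooth metrics on } N\\
\cH^s,\ \cH^s_\infty & \text{Hausdorff measure and Hausdorff content}\\
|M| & \text{the multiplicity one varifold of } M\\
\mathbf F & \text{the varifold distance, for a fixed background metric}\\
\Per(E;W) & \text{the perimeter of } E \text{ in } W\\
\Pi & \text{the projection } (g,M)\mapsto g\\
\cN(g) & \text{the set } \{M:(g,M)\in\cN\}\\
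w_+,\ w_- & \max(w,0) \text{ and } \min(w,0), \text{ so that } w=w_++w_-
\end{array}
\]

\subsection{Preliminaries from geometric measure theory}

A \textit{minimal hypersurface} is a non-empty, compact, connected set $M=\overline{\reg M}$ of finite area such that $|M|$ is stationary and $\cH^{n-2}(\sing M)=0$. Here $\reg M$ is the set of points near which $M$ is a smooth, embedded hypersurface. It may be one-sided. We call $M$ a \textit{minimizing boundary in $U$} if $M\cap U$ is the support of the perimeter measure of a set $E\subset U$ with $\Per(E;W)\leq\Per(E';W)$ whenever $E\triangle E'\Subset W\Subset U$. The $C^\infty$ topology and $\mathbf F$ make $\cA_U$ a separable metric space.

We use the following facts; for the first two see \cite{S1}.
\begin{itemize}
\item[(P1)] Suppose $g_k\to g$ and $|M_k|\to|M|$. By the monotonicity formula and Allard's theorem, $M_k\to M$ in the Hausdorff distance, and smoothly with one sheet near compact subsets of $\reg M$.
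\item[(P2)] Minimizing boundaries in $U$, for converging metrics, subconverge to a minimizing boundary, both as sets in $L^1_{loc}$ and as varifolds. The singular set of a minimizing boundary has dimension at most $n-7$. A point at which a tangent cone lies in a half-space is regular.
\item[(P3)] $\reg M$ is connected \cite[Theorem A]{I}. By unique continuation, a closed stationary hypersurface with $\cH^{n-2}$-null singular set which contains an open piece of $M$ therefore contains $M$.
\item[(P4)] If $E_1\subset E_2$ minimize perimeter in $U$, the intersection of their boundaries is a union of common connected components \cite{S2}.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.4 and Corollary 1.6]{CMSW}}]\label{cmsw}
Consider a family of pairwise disjoint minimizing boundaries in a Riemannian manifold $W^{n+1}$, whose singular sets lie in a fixed compact set. Let $\mathfrak T$ be a Lipschitz function on their union which is constant on each of them. For almost every $t\in\R$, each member on which $\mathfrak T=t$ is smooth if $n+1\leq 11$, and has singular set of dimension at most $n-10-\epsilon_n$ if $n+1\geq 12$. Here $\epsilon_n\in(0,1]$ depends only on $n$.
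\end{theorem}

Finally we recall from \cite{HSY} that a Borel subset of $C^\infty(N)$ is \textit{shy} if, for example, it meets every translate of some finite dimensional subspace in a Lebesgue null set. Subsets and countable unions of shy sets are shy. The complement of a shy set is called \textit{prevalent}, and is dense.

\section{A Harnack inequality for crossing minimizers}

In this section and the next we fix $(g_0,M_0)\in\cA_U$, with minimizing set $E_0\subset U$. We write $S=\sing M_0$ and $R=\reg M_0$. For normal sections on $R$ let
$$L=\Delta+V,\qquad V=|A|^2+\mathrm{Ric}(\nu,\nu),\qquad q(a,b)=\langle\nabla a,\nabla b\rangle-V\langle a,b\rangle.$$
On $R\cap U$ we identify sections with functions, using the outer normal of $E_0$.

Choose smooth functions $\eta,\zeta:N\to[0,1]$ with
$$\eta^2+\zeta^2=1,\qquad \spt\eta\subset U,\qquad \eta=1\text{ near }S,\qquad M_0\not\subset\spt\eta.$$
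If $S=\emptyset$ we take $\eta=0$. Let $\Omega\Subset R$ be a smooth open set containing $M_0\cap\spt\zeta$. Let $T\subset N$ be a thin, closed, normal tube over $\overline\Omega$ with $T\cap M_0=\overline\Omega$. The norm of $L^2(\Omega)$ is denoted by $\|\cdot\|$.

By (P1), if $(g,M)\in\cA_U$ is close enough to $(g_0,M_0)$, then over a given compact subset of $R$ the hypersurface $M$ is the normal graph of a small section $u$. By (P2) and the constancy theorem, after complementing its minimizing set $E$ in some components of $U$, we may also assume the following on a given compact subset of $U$. The set $E$ agrees with $E_0$ outside a thin neighbourhood of $M_0$, and in the graphical region it is the subgraph of $u$.

Let $F_g[u]=F_g(x,u,\nabla u)$ be the $g$-area integ	rand of normal graphs. All integrals over $R$ are taken with respect to the area of $(M_0,g_0)$. Let $\cE_g$ be the Euler-Lagrange operator, so that $\int DF_g[u](\varphi)=\int\langle\cE_g(u),\varphi\rangle$. We have $D^2F_{g_0}[0]=q$.

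\begin{definition}
A \textit{pair} consists of $(g_1,M_1),(g_2,M_2)\in\cA_U$ such that $g_1=g_2$ outside $T$. A statement holds \textit{for close pairs} if it holds whenever both members lie in a sufficiently small neighbourhood of $(g_0,M_0)$.
\end{definition}

For a close pair we set
$$w=u_2-u_1,\qquad h=-\cE_{g_1}(u_2),\qquad \tilde q=\int_0^1D^2F_{g_1}[u_1+tw]\,dt.$$
Then $h$ vanishes outside $\overline\Omega$. If $\tilde L$ is the self-adjoint operator with $\int\tilde q(a,b)=-\int\langle\tilde La,b\rangle$, we have
\begin{equation}\label{eqw}
\tilde Lw=h.
\end{equation}
As the pair tends to $(g_0,M_0)$, $\tilde L$ tends to $L$ smoothly on compact subsets of $R$.

\begin{lemma}\label{comp}
Let $K\subset R\cap U$ be compact. For close pairs the following holds. If $\varphi$ is supported in $K$ and small in $C^1$, and $\xi=\eta w_\pm+\varphi$, then
$$I(\xi):=\int\Big(F_{g_1}[u_1+\xi]-F_{g_1}[u_1]+F_{g_2}[u_2-\xi]-F_{g_2}[u_2]\Big)\geq 0.$$
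The integral is over any compact domain containing $\overline\Omega\cup K$.
\end{lemma}

\begin{proof}
Outside $\overline\Omega\cup K$ we have $g_1=g_2$ and $\xi=w_\pm$. There $u_1+\xi$ and $u_2-\xi$ are the maximum and the minimum of $u_1,u_2$ in some order, so the integrand vanishes almost everywhere.

Consider $w_+$. Take a thin tube $T'$ over a compact domain $D\subset R$ whose interior contains $\overline\Omega\cup K$. Inside $T'$ replace $E_1$ and $E_2$ by the subgraphs of $u_1+\xi$ and $u_2-\xi$. Outside $T'$, near $M_0\setminus D$, replace them by $E_1\cup E_2$ and $E_1\cap E_2$. The two prescriptions match along $\partial T'$, and all changes are compactly supported in $U$. Outside $T'$ the changes occur where $g_1=g_2$, and there
$$\Per(E_1\cup E_2)+\Per(E_1\cap E_2)\leq\Per(E_1)+\Per(E_2).$$
Adding the minimality inequalities for $E_1$ and $E_2$ gives $I(\xi)\geq0$. For $w_-$, exchange the union and the intersection.
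\end{proof}

We need an expansion of $I$. Put $G=F_{g_2}-F_{g_1}$. It vanishes outside $\overline\Omega$, and $\int DG[u_2](\xi)=\int h\xi$. We apply Taylor's formula to $G$, and the fundamental theorem of calculus in $\sigma$ and $\tau$ to $F_{g_1}[u_1+\sigma\xi+\tau(w-\xi)]$. This gives
\begin{equation}\label{exp}
I(\xi)=\int\hat q(\xi,\xi-w)-\int h\xi+O\big(\|g_1-g_2\|_{C^2}\|\xi\|_{H^1(\Omega)}^2\big),
\end{equation}
where $\hat q=\int_0^1\int_0^1D^2F_{g_1}[u_1+\sigma\xi+\tau(w-\xi)]\,d\sigma\,d\tau$.

\begin{theorem}\label{harnack}
For every compact domain $K\subset R$ there is $C$ such that for close pairs
$$\|w\|_{H^2(K)}\leq C(\|w\|+\|h\|).$$
\end{theorem}

\begin{proof}
Let $a=\|w\|_{H^1(\Omega)}+\|h\|$. We first show that for each $\varphi\in C^2_c(R\cap U)$ and for close pairs,
\begin{equation}\label{flux}
\Big|\int|w|\,\tilde L\varphi\Big|\leq C(\varphi)\,a.
\end{equation}
Put $\xi_0=\eta w_+$. Outside $\overline\Omega$ we have $\hat q(\xi_0,\xi_0-w)=-\hat q(w_+,w_-)=0$ almost everywhere. Hence \eqref{exp} gives $I(\xi_0)\leq Ca^2$. By Lemma \ref{comp} and Taylor's formula, for $t$ in a fixed interval around $0$,
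$$0\leq I(\xi_0+t\varphi)\leq Ca^2+tB+Ct^2,\qquad B=\int\big(DF_{g_1}[u_1+\xi_0]-DF_{g_2}[u_2-\xi_0]\big)(\varphi).$$
Since $a$ is small, it follows that $|B|\leq Ca$. Outside $\overline\Omega$ the integrand of $B$ is
$$\big(DF_{g_1}[\max(u_1,u_2)]-DF_{g_1}[\min(u_1,u_2)]\big)(\varphi)=\tilde q(|w|,\varphi),$$
with no error term. The contribution of $\Omega$ to $B$ is $O(a)$, because
$$\int DG[u_2-\xi_0](\varphi)=\int h\varphi+O(\|w\|_{H^1(\Omega)}).$$
Also $\int_\Omega\tilde q(|w|,\varphi)=O(a)$. Thus $\int\tilde q(|w|,\varphi)=O(a)$, which is \eqref{flux}.

Let $R'$ be the set of points of $R$ having a neighbourhood on which the $L^1$ norm of $w$ is at most $Ca$, for some $C$ and for close pairs. It is open and contains $\Omega$. Let $x\in R$ be a boundary point of $R'$; then $x\in U$. In a coordinate chart of $R\cap U$ choose a ball $B(x',r)\ni x$ with compact closure and $x'\in R'$. Choose $r'<r$ so that the $L^1$ bound holds on $B(x',r')$. Put $\rho(z)=(r^2-|z-x'|^2)_+$ and $\varphi=\rho^j$. On $B(x',r)\setminus B(x',r')$, ellipticity gives
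$$\tilde L\varphi\geq \big(cj(j-1)-Cj\big)\rho^{j-2}\geq\rho^{j-2}$$
if $j$ is large. So \eqref{flux} yields $\int|w|\rho^{j-2}\leq Ca$, and $x\in R'$. Since $R$ is connected, $R'=R$.

Interior estimates for \eqref{eqw} now give $\|w\|_{H^2(K)}\leq Ca$. We may assume $\overline\Omega\subset K$. The theorem follows from the interpolation inequality $\|w\|_{H^1(\Omega)}\leq\varepsilon\|w\|_{H^2(\Omega)}+C_\varepsilon\|w\|$.
\end{proof}

Consider a sequence of pairs tending to $(g_0,M_0)$, and positive numbers $c_k\to0$ with $\|w_k\|+\|h_k\|=O(c_k)$. By Theorem \ref{harnack}, along a subsequence $w_k/c_k$ converges to a section $v$ on $R$. The convergence is weak in $H^2_{loc}$, strong in $H^1_{loc}$, and smooth on compact subsets of $R\setminus\overline\Omega$. Moreover $h_k/c_k\rightharpoonup Lv$. We call any such $v$ a \textit{limit field}. The next lemma is all we need to know about the behaviour of $v$ near $S$.

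\begin{lemma}
For every limit field $v$ and every $\varphi\in C_c^\infty(R\cap U)$,
\begin{equation}\label{key}
\int|\nabla\eta|^2v_\pm^2-\int\eta^2v_\pm Lv+2\int q(\eta v_\pm,\varphi)+\int q(\varphi,\varphi)\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{comp} and \eqref{exp} to $\eta(w_k)_\pm+c_k\varphi$, divide by $c_k^2$, and let $k\to\infty$. With $\xi=\eta v_\pm+\varphi$ we get
$$\int q(\xi,\xi-v)-\int\xi Lv\geq0.$$
Almost everywhere,
$$q(\eta v_\pm,\eta v_\pm-v)=|\nabla\eta|^2v_\pm^2+q\big(v,(\eta^2-\eta)v_\pm\big).$$
Both $(\eta^2-\eta)v_\pm$ and $\varphi$ have compact support in $R$, so we may integrate by parts. This gives \eqref{key}.
\end{proof}

\section{Proof of the structure theorem}

Let $\theta$ be a smooth function, supported in $U$, which equals $1$ near $\spt\eta$. We regard it as a normal section on $R$.

\begin{lemma}\label{linear}
There is $\lambda>0$ such that the following hold for every limit field $v$.
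\begin{itemize}
\item[(a)] If $Lv=\lambda\mathbf 1_\Omega v$, then $v=0$ on $\Omega$.
\item[(b)] If $Lv=\lambda\mathbf 1_\Omega(v-\theta)$, then $v>0$ on $R\setminus\overline\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\varphi=0$ in \eqref{key} and add the two inequalities. We get $\int\eta^2vLv\leq\int|\nabla\eta|^2v^2$. Integration by parts gives
$$\int\zeta^2\langle v,Lv\rangle=\int|\nabla\zeta|^2|v|^2-\int q(\zeta v,\zeta v)\leq C\|v\|^2.$$
Therefore, for some $C_0>0$ independent of $v$,
\begin{equation}\label{garding}
\int_\Omega\langle v,Lv\rangle\leq C_0\|v\|^2.
\end{equation}
This proves (a) for all $\lambda\geq 2C_0$.

For (b) we may assume $S\neq\emptyset$. From \eqref{garding} we get $\|v\|\leq2\|\theta\|$. We claim that if $\lambda$ is large, then $v>0$ on the compact set
$$Z=M_0\cap\spt\eta\cap\spt\zeta\subset\Omega.$$
On a fixed neighbourhood of $Z$, the function $z=1-v$ solves $\Delta z=(\lambda-V)z+V$. Let $V_0=\sup_\Omega|V|$ and $\lambda>5V_0$. Then $z'=(z-\frac14)_+$ satisfies $\Delta z'\geq(\lambda-V_0)z'$ weakly. Testing with a fixed cut-off function, we see that the $L^1$ norm of $z'$ near $Z$ is at most $C/(\lambda-V_0)$. As $z'$ is subharmonic, $\sup_Zz'\leq C/(\lambda-V_0)$. This proves the claim.

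Since $\nabla\eta$ vanishes on $R\setminus Z$, we have $|\nabla\eta|^2v_-^2=0$. Also
$$\eta^2v_-Lv=\lambda\mathbf 1_\Omega\,\eta^2v_-(v_--1)\geq0.$$
So \eqref{key} gives $2\int q(\eta v_-,\varphi)+\int q(\varphi,\varphi)\geq0$ for all $\varphi$. Scaling $\varphi$, we find that the non-positive function $\eta v_-$ solves $(\Delta+V)(\eta v_-)=0$ on $R$. It vanishes on an open set and $R$ is connected, so it is zero.

Thus on $R\cap\{\eta>0\}$ we have $v\geq0$ and $Lv-\lambda\mathbf 1_\Omega v\leq0$. Every component of this set has a boundary point in $Z$, where $v>0$. By the strong maximum principle $v>0$ on the whole set, which contains $R\setminus\overline\Omega$.
\end{proof}

We fix this $\lambda$. Let $\psi_1,\psi_2,\dots$ be an orthonormal basis of the $L^2$ normal sections on $\Omega$, with each $\psi_i$ smooth and compactly supported in $\Omega$. Let $P_m$ be the orthogonal projection onto the span of $\psi_1,\dots,\psi_m$.

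\begin{proposition}\label{apriori}
Let $\Gamma\subset R\setminus\overline\Omega$ be compact. There are $C_1\geq1$ and $c_1>0$ such that for all large $m$ and for close pairs:
\begin{itemize}
\item[(a)] $\|w\|+\|h\|\leq C_1\|h-\lambda P_mw\|$.
\item[(b)] If $S\neq\emptyset$, $t>0$ and $\|h-\lambda P_m(w-t\theta)\|\leq c_1t$, then $w\geq c_1t$ on $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
If (a) fails, there are $m_k\to\infty$ and pairs tending to $(g_0,M_0)$ with
$$c_k:=\|w_k\|+\|h_k\|>k\|h_k-\lambda P_{m_k}w_k\|.$$
The resulting limit field solves $Lv=\lambda\mathbf 1_\Omega v$. By Lemma \ref{linear}(a), $\|w_k\|=o(c_k)$. Then $\|h_k\|=o(c_k)$ as well, which is absurd.

If (b) fails, there are $m_k\to\infty$, $t_k>0$ and pairs tending to $(g_0,M_0)$ with
$$\|h_k-\lambda P_{m_k}(w_k-t_k\theta)\|\leq t_k/k,\qquad\min_\Gamma w_k<t_k/k.$$
Since $\|\theta\|>0$, we have $t_k\to0$. By (a), $\|w_k\|+\|h_k\|=O(t_k)$. A subsequence of $w_k/t_k$ therefore tends to a limit field with $Lv=\lambda\mathbf 1_\Omega(v-\theta)$ and $\min_\Gamma v\leq0$. This contradicts Lemma \ref{linear}(b).
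\end{proof}

Next we pass from a gap on $\Gamma$ to a gap near the singular set. The argument follows the idea of Ilmanen's maximum principle \cite{I}.

\begin{lemma}\label{separation}
Suppose $S\neq\emptyset$. There are open sets $S\subset W_1\Subset W_2\Subset U\setminus T$, a compact set $\Gamma\subset R\setminus\overline\Omega$ and $c_2>0$ such that close pairs with $\min_\Gamma w>0$ satisfy
$$\dist(M_1\cap\overline{W}_2,M_2\cap\overline{W}_2)\geq c_2\min_\Gamma w.$$
\end{lemma}

\begin{proof}
Here $n\geq7$. Let $g$ be near $g_0$, with distance $d$. Let $x\neq x'$ be nearby points, and identify their tangent spaces by parallel transport. The second variation of arc length gives
\begin{equation}\label{hess}
\nabla^2d\big((X,X'),(X,X')\big)\leq\frac{|(X-X')^\perp|^2}{d}+C_2\,d
\end{equation}
for unit vectors $X,X'$. Here $\perp$ denotes the part orthogonal to the geodesic from $x$ to $x'$, and $C_2$ depends only on a curvature bound.

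We first construct a smooth function $\Psi>0$ on $N$ such that, on a neighbourhood of $S$ and for $g$ near $g_0$,
\begin{equation}\label{weight}
\tr_Q\nabla^2\Psi\geq(nC_2+1)\Psi\quad\text{for every tangent hyperplane }Q.
\end{equation}
Let $\rho$ be the $g_0$-distance to a point $z$, and let $b_{z,r}=-r^{n-3}(\rho^2+r^2)^{-(n-5)/2}$. For $\rho\leq r_0$, where $r_0$ depends only on $g_0$,
$$\tr_Q\nabla^2b_{z,r}\geq2(n-5)\,r^{n-3}(\rho^2+r^2)^{-(n-3)/2}.$$
Cut $b_{z,r}$ off between the radii $r_0/2$ and $r_0$. For $r<r_0/2$ the trace is then at least $c>0$ on $B(z,r)$, and at least $-Cr^{n-3}$ everywhere. Cover $S$ by finitely many balls $B(z_i,r_i)$ with $\sum r_i^{n-3}$ small, and let $b$ be the sum of the corresponding functions. Then $\tr_Q\nabla^2b\geq c/2$ near $S$, so $\Psi=e^{Kb}$ satisfies \eqref{weight} for large $K$.

Choose smooth open sets $S\subset W_1\Subset W_2\Subset W_3\Subset U\setminus T$ on which \eqref{weight} holds. Let $\Gamma\subset R\setminus\overline\Omega$ be a compact neighbourhood of $M_0\cap(\overline{W}_3\setminus W_1)$. Consider a close pair with $w>0$ on $\Gamma$. On $W_3$ the two metrics agree.

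We claim that $M_1\cap M_2\cap W_3=\emptyset$. In $\overline{W}_3\setminus W_1$ we have $E_1\subset E_2$, with disjoint boundaries. So $E_1\cap E_2$ and $E_1\cup E_2$ are competitors for $E_1$ and $E_2$ in $W_3$. As in Lemma \ref{comp}, $E_1\cap E_2$ then has the same perimeter as $E_1$, and is minimizing in $W_3$. Replace $M_1\cap W_3$ by its boundary. We get a closed stationary hypersurface with the same area as $M_1$, which shares an open piece with $M_1$. By (P3) it equals $M_1$. Now (P4), applied to $E_1\cap E_2\subset E_2$, shows that $M_1\cap M_2\cap W_3$ is a union of components of $M_1\cap W_3$. Each component meets $W_3\setminus\overline{W}_1$, since $M_1$ is connected and not contained in $W_3$. The claim follows.

Let $\tau>0$ be the minimum of $d(x,x')/\Psi(x)$ over $x\in M_1\cap\overline{W}_2$ and $x'\in M_2\cap\overline{W}_2$, and let $(x,x')$ attain it. It is enough to treat the case where $\tau$ is less than a small fixed constant. If $x$ or $x'$ lies in $\partial W_2$, both points lie on the graphs over $\Gamma$. Then $d(x,x')\geq\frac12\min_\Gamma w$, and we are done.

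Suppose that $x,x'\in W_2$. Near $x'$, $M_2$ avoids the open ball of radius $d(x,x')$ about $x$. Near $x$, $M_1$ avoids $\{d(\cdot,x')<\tau\Psi\}$, whose boundary is smooth at $x$. By (P2) both points are regular. Let $\omega$ be the unit tangent of the geodesic from $x$ to $x'$. The first order conditions say that $T_{x'}M_2$ is orthogonal to $\omega$, and $T_xM_1$ is orthogonal to $\omega+\tau\nabla\Psi$. So these planes have orthonormal bases $X_i'$ and $X_i$ with
$$X_i=X_i'\quad(i<n),\qquad X_n=\cos\vartheta\,X_n'+\sin\vartheta\,\omega,\qquad\vartheta=O(\tau).$$
In particular $|(X_n-X_n')^\perp|=O(\tau^2)$. Sum the second derivatives of $d-\tau\Psi$ on $M_1\times M_2$ in the directions $(X_i,X_i')$. Both mean curvatures vanish, so \eqref{hess} and \eqref{weight} give
$$0\leq O(\tau^3)+nC_2\tau\Psi(x)-(nC_2+1)\tau\Psi(x).$$
This is impossible for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
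Take $\Gamma,W_1,W_2$ from Lemma \ref{separation}; if $S=\emptyset$, take them empty. Fix $m$ so large that Proposition \ref{apriori} holds and, if $S\neq\emptyset$, so that $P_m\theta\neq0$. Write $P=P_m$, and identify $\R^m$ with the span of $\psi_1,\dots,\psi_m$. Choose $f_i\in C^\infty(N)$, supported in $T$, whose normal gradient along $M_0$ is $\psi_i$. The neighbourhood $\cN$ will be a small closed ball about $(g_0,M_0)$.

(i) By (P1), if $\cN$ is small, its hypersurfaces have their singular sets in $W_1$. Outside $W_1$ they lie in graphs which are uniformly small in $C^3$ over a fixed compact domain of $R$. Let $(g_k,M_k)\in\cN$ and $g_k\to g$. The graphs subconverge by elliptic estimates, and the $M_k\cap U$ subconverge by (P2). The limit is a stationary hypersurface $M$ of multiplicity one, which is a minimizing boundary in $U$ and is smooth outside $U$. It is connected, being a Hausdorff limit of connected sets. Hence $(g,M)\in\cN$.

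(ii) Consider a pair in $\cN$ with $g_2=e^{2f/n}g_1$. The $g_1$-area is the $g_2$-area with weight $e^{-f}$, and $M_2$ is $g_2$-minimal. The first variation formula therefore gives
$$h=e^{-f}F_{g_2}[u_2]\,\langle\nabla^\perp f,\partial\rangle_{g_2}$$
on the graph of $u_2$. Here $\nabla^\perp f$ is the part of the gradient normal to $M_2$, and $\partial$ is the coordinate field along the fibres of the tube. Suppose $f=f_s+f'$, and let $\|\nabla f'\|_{M_2}$ be the $L^2$ norm of the ambient gradient of $f'$ on the graph of $u_2$ over $\Omega$. Given $\varepsilon>0$, if $\cN$ is small enough then
\begin{equation}\label{hs}
\|h-s\|\leq\varepsilon|s|+C\|\nabla f'\|_{M_2}.
\end{equation}
We require $4C_1\varepsilon\leq1$ and $2C_1\varepsilon\lambda\|\theta\|\leq c_1$. Proposition \ref{apriori}(a) and \eqref{hs} give
\begin{equation}\label{main}
\|w\|+|s|\leq2C_1|s-\lambda Pw|+C\|\nabla f'\|_{M_2}.
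\end{equation}
Now define
$$y(s,M)=s-\lambda Pu_M.$$
This map is Lipschitz on $X_g$. For two points of $X_g$ we apply \eqref{main} with $s=s_2-s_1$ and $f'=0$, and get
\begin{equation}\label{bilip}
\|u_2-u_1\|+|s_2-s_1|\leq2C_1\,|y(s_2,M_2)-y(s_1,M_1)|.
\end{equation}
By (P3) the left side vanishes only if the two points coincide. Finally, $s$ is bounded on $X_g$, so $X_g$ is compact by (i).

(iii) Let $e=-\lambda P\theta$, and suppose $y(s_2,M_2)-y(s_1,M_1)=te$. By symmetry we may assume $t>0$. Then $s_2-s_1=\lambda P(w-t\theta)$. By \eqref{hs} and \eqref{bilip},
$$\|h-\lambda P(w-t\theta)\|\leq\varepsilon|s_2-s_1|\leq2C_1\varepsilon t|e|\leq c_1t.$$
Proposition \ref{apriori}(b) gives $w\geq c_1t$ on $\Gamma$, and Lemma \ref{separation} completes the proof.
\end{proof}

\section{Proof of the main theorems}

We first work in one neighbourhood $\cN$ given by Theorem \ref{structure}, and keep the notation of its proof. For a metric $g$ let $Y=y(X_g)$, a compact subset of $\R^m$. The map $y(s,M)\mapsto s$ extends from $Y$ to a Lipschitz map $\sigma:\R^m\to\R^m$. The fibre $Y\cap\sigma^{-1}(s)$ corresponds to $\cN(g^s)$.

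We call $s$ \textit{regular} if this fibre is finite, and each of its points is a Lebesgue density point of $Y$ at which $\sigma$ has an invertible differential.

\begin{lemma}\label{regular}
For every $g$, almost every $s\in\R^m$ is regular.
\end{lemma}

\begin{proof}
By the area formula, $\int\#(Y\cap\sigma^{-1}(s))\,ds=\int_Y|\det D\sigma|<\infty$. The same formula shows that $\sigma$ maps null sets, and the set $\{\det D\sigma=0\}$, to null sets. It remains to apply the theorems of Lebesgue and Rademacher.
\end{proof}

Let $\mathcal B\subset\cN$ be the set of $(g,M)$ such that $M$ violates the conclusion of Theorem \ref{generic}(ii).

\begin{lemma}\label{smooth}
$\Pi(\mathcal B)$ is a countable union of closed, nowhere dense sets. For every $g$, the set $\{s:g^s\in\Pi(\mathcal B)\}$ is null.
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$, since otherwise $\mathcal B$ is empty. By (P1), singular sets are upper semicontinuous. So the conditions $\sing M\neq\emptyset$ and $\cH^\beta_\infty(\sing M)\geq1/j$ are closed. Hence $\mathcal B$ is a countable union of closed sets. By properness, so is $\Pi(\mathcal B)$.

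Fix $g$, and let $Y'\subset Y$ be the Borel set corresponding to $\mathcal B$. Consider a line $y_0+\R e$. When $y_0+te\in Y$, let $M_t$ be the corresponding hypersurface. By Theorem \ref{structure}(iii), the $M_t\cap W_2$ are pairwise disjoint minimizing boundaries for the one metric $g$, and their singular sets lie in $\overline{W}_1$. Moreover, the function which equals $t$ on $M_t\cap W_2$ is Lipschitz. Theorem \ref{cmsw}, applied in each component of $W_2$, shows that the line meets $Y'$ in a set of length zero. By Fubini's theorem $Y'$ is null, and hence so is $\sigma(Y')$. In particular $\Pi(\mathcal B)$ has empty interior.
\end{proof}

To treat Jacobi fields we perturb the metric while keeping the hypersurfaces fixed. We must check that no new ones appear.

\begin{lemma}\label{nonew}
Suppose that $0$ is regular for $g$. Let $f\in C^\infty(N)$ be supported in $T$, with $f=0$ and $\nabla f=0$ on every member of $\cN(g)$. Put $g_\tau=e^{2\tau f/n}g$. Then $\cN(g_\tau)\subset\cN(g)$ for all small $\tau$.
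\end{lemma}

\begin{proof}
Suppose that $\tau_k\to0$ and $M_k\in\cN(g_{\tau_k})\setminus\cN(g)$. By properness we may assume that $M_k\to M\in\cN(g)$. Let $u_k,u$ be the corresponding graphs, and put
$$\delta_k=\|u_k-u\|,\qquad z_k=-\lambda P(u_k-u).$$
Since $M$ is also minimal for $g_{\tau_k}$, (P3) gives $\delta_k>0$. On the graph of any small section $u'$ we have $|\nabla f|\leq C|u'-u|$. Apply \eqref{main} to the pair $(g,M)$, $(g_{\tau_k},M_k)$, with $s=0$ and $f'=\tau_kf$. We get $\delta_k\leq2C_1|z_k|+C|\tau_k|\delta_k$. So $|z_k|$ is comparable to $\delta_k$.

As $y(0,M)$ is a density point of $Y$, there are $(s_k,M_k')\in X_g$ with
\begin{equation}\label{approx}
y(s_k,M_k')-y(0,M)=z_k+o(\delta_k).
\end{equation}
As $\sigma$ has an invertible differential at $y(0,M)$, we have $|s_k|\geq c\delta_k$ for some $c>0$.

Let $u_k'$ be the graph of $M_k'$. By \eqref{bilip}, $\|u_k'-u\|\leq C\delta_k$. Equation \eqref{approx} says that $s_k-\lambda P(u_k'-u_k)=o(\delta_k)$. Apply \eqref{main} to the pair $(g_{\tau_k},M_k)$, $(g^{s_k},M_k')$, with $s=s_k$ and $f'=-\tau_kf$. We obtain
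$$|s_k|\leq2C_1|s_k-\lambda P(u_k'-u_k)|+C|\tau_k|\,\|u_k'-u\|=o(\delta_k),$$
which is a contradiction.
\end{proof}

\begin{lemma}\label{nondeg}
The metrics $g$ for which $\cN(g)$ has a degenerate member form a meagre subset of $\cG$.
\end{lemma}

\begin{proof}
Fix a continuous function $\beta\geq0$ on $N$ which is positive exactly in the interior of $T$. Let $\mathcal D_j$ be the set of $(g,M)\in\cN$ such that $\reg M$ carries a Jacobi field $v$ with
$$\int\beta|v|^2=1,\qquad\int(|\nabla v|^2+|v|^2)\leq j.$$
By unique continuation and (P3), every degenerate member of $\cN$ lies in some $\mathcal D_j$. By (P1), elliptic estimates and Fatou's lemma, $\mathcal D_j$ is closed. So $\Pi(\mathcal D_j)$ is closed. It remains to show that every metric can be approximated by metrics outside $\bigcup_j\Pi(\mathcal D_j)$.

By Lemma \ref{regular}, it is enough to approximate a metric $g$ for which $0$ is regular. Let $\cN(g)=\{M^1,\dots,M^l\}$. By (P3), for each $i$ there is a small ball in the interior of $T$ which is centred on $M^i$ and misses the other $M^{i'}$. Let $\chi_i\geq0$ be a smooth function supported in this ball and positive at its centre. Put
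$$f=\tfrac12\sum_i\chi_i\dist(\cdot,M^i)^2.$$
By Lemma \ref{nonew}, $\cN(g_\tau)\subset\{M^1,\dots,M^l\}$ for small $\tau$. The Jacobi operator of $M^i$ in the metric $g_\tau$ is $L_i-\tau\chi_i$, where $L_i$ is its Jacobi operator in $g$.

We claim that $M^i$ is degenerate for at most countably many $\tau$. Since $\cH^{n-2}(\sing M^i)=0$, truncation and the usual cut-off argument show that compactly supported sections are dense in $W^{1,2}(\reg M^i)$. Since $M^i$ is stable near its singular set, these sections satisfy $\int|A|^2|\varphi|^2\leq C\|\varphi\|_{W^{1,2}}^2$. Hence the index form of $M^i$ is continuous and symmetric on $W^{1,2}$.

Let $v$ and $v'$ be non-trivial Jacobi fields in $W^{1,2}$ for parameters $\tau\neq\tau'$. Testing each equation with the other field gives $\int\chi_i\langle v,v'\rangle=0$. By unique continuation, neither field is zero in $L^2(\chi_i\,d\cH^n)$. This space is separable, so the claim follows.

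Thus there are arbitrarily small $\tau$ for which all members of $\cN(g_\tau)$ are non-degenerate.
\end{proof}

We now pass to the global statements. Let $\mathcal U$ be the family of finite unions of members of a countable basis of $N$, including the empty union. Every open neighbourhood of a compact set contains a neighbourhood which belongs to $\mathcal U$. For each $U\in\mathcal U$, the separable metric space $\cA_U$ is covered by the interiors of countably many neighbourhoods as in Theorem \ref{structure}. We list all of these, for all $U\in\mathcal U$, as $\cN_1,\cN_2,\dots$. For every metric $g$, the set of admissible minimal hypersurfaces is $\bigcup_j\cN_j(g)$.

\begin{proof}[Proof of Theorem \ref{prevalent}]
Fix $j$. By properness, the condition that $\cN_j(g')$ has $k$ members at mutual $\mathbf F$-distance at least $1/i$ is closed in $g'$. So the set of $f\in C^\infty(N)$ for which $\cN_j(e^{2f}g)$ is infinite, or has a member violating Theorem \ref{generic}(ii), is Borel. By Lemmas \ref{regular} and \ref{smooth}, it meets every translate of the span of $f_1,\dots,f_m$ in a null set. Hence it is shy, and so is the union over $j$.

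Let $g'=e^{2f}g$ with $f$ outside this union. Only the last assertion of the theorem remains to be checked. If $M_k$ and $M$ are as stated there, then for some $U\in\mathcal U$ and all large $k$, the pairs $(g',M_k)$ lie in $\cA_U$ and converge to $(g',M)\in\cA_U$. So for large $k$ the $M_k$ lie in one finite set $\cN_j(g')$, and $M_k=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Parts (i) and (ii) follow from Lemmas \ref{nondeg} and \ref{smooth}, applied to each $\cN_j$.

For (iii), fix $j$ and put $\mathcal K_j(g)=\cN_1(g)\cup\dots\cup\cN_j(g)$. Let $\Sigma_j(g)\subset\R$ be the set of sums of at most $j$ areas of members of $\mathcal K_j(g)$, with repetitions allowed. By properness, both sets are compact and upper semicontinuous in $g$. So for each $i$ the conditions
$$\cH^{1/i}_\infty(\mathcal K_j(g))<1/i,\qquad\cH^{1/i}_\infty(\Sigma_j(g))<1/i$$
define an open subset of $\cG$. This subset is dense, because by the preceding proof $\mathcal K_j(g)$ is finite for a dense set of $g$. Part (iii) holds on the intersection of these open sets over all $i$ and $j$.
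\end{proof}

\section{Some further remarks}

White \cite{W2} proved that a smooth, non-degenerate minimal submanifold of index $p$ solves a local $p$-parameter min-max problem. We show that any singular minimal boundary with such a property is admissible. The proof is in the spirit of the deformations in \cite{CLS}.

\begin{proposition}\label{minmax}
Let $M=\partial E$ be a minimal hypersurface, and let $p\geq0$. Let $\{\Phi_v\}_{v\in\overline B^p}$ be a smooth family of diffeomorphisms, supported in a fixed compact subset of $N\setminus\sing M$, with $\Phi_0=\mathrm{Id}$ and $\Per(\Phi_vE)<\Per(E)$ for $v\neq0$. Suppose there is $\delta>0$ such that $\sup_v\Per(E_v)\geq\Per(E)$ for every $L^1$-continuous family $\{E_v\}_{v\in\overline B^p}$ with
$$E_v=\Phi_vE\ \text{ for }|v|=1,\qquad\mathrm{Vol}(E_v\triangle\Phi_vE)<\delta\ \text{ for all }v.$$
Then $M$ is admissible.
\end{proposition}

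\begin{proof}
Choose $\gamma>0$ with $\Per(\Phi_vE)\leq\Per(E)-\gamma$ for $|v|\geq1/2$. Cover $\sing M$ by finitely many balls $B(x_i,r_i)$, away from the supports of the $\Phi_v$, with $\kappa=\sum r_i^n$ small. For $0\leq t\leq1$ put $U_t=\bigcup B(x_i,tr_i)$. Then $\mathrm{Vol}(U_1)<\delta$ and $\Per(U_t)\leq C\kappa$. By the monotonicity formula, $\Per(E;U_1)\leq C\kappa$.

Suppose that $E'\triangle E\Subset U_1$ and $\Per(E')<\Per(E)$. The sets $E^t=(E'\cap U_t)\cup(E\setminus U_t)$ join $E$ to $E'$ continuously in $L^1$, and
$$\Per(E^t)\leq\Per(E)+\Per(E';U_1)+\Per(U_t)\leq\Per(E)+\gamma/2.$$
Put $E_v=\Phi_vE^{t(v)}$, where $t(v)=\min(1,2-2|v|)$. Then
$$\Per(E_v)=\Per(\Phi_vE)+\Per(E^{t(v)})-\Per(E)\leq\max\{\Per(E'),\Per(E)-\gamma/2\}.$$
This contradicts the hypothesis. So $E$ is minimizing in $U_1$.
\end{proof}

\begin{remark}
A smooth, non-degenerate minimal hypersurface is isolated in the $\mathbf F$ metric. So when $n+1\leq11$, the conclusions of Theorem \ref{prevalent} also hold for a generic metric. For $n+1\geq12$ we obtain countability only in the prevalent sense.
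\end{remark}

\begin{remark}
The number $11$ enters only through Theorem \ref{cmsw}. If that theorem is extended to higher dimensions, Theorem \ref{generic}(ii) extends with the same proof.
\end{remark}

\begin{remark}
Let $g$ be arbitrary. Suppose that $M_k\neq M$ converge to $M$ with multiplicity one, and are minimizing boundaries in a fixed neighbourhood of $\sing M$. Theorem \ref{harnack}, with $h=0$, produces a non-trivial Jacobi field on $\reg M$. In \cite[Section 6]{Dey} such a field is obtained under the assumption $M_k\cap M=\emptyset$.
\end{remark}

\begin{remark}\label{limit}
A hypersurface of finite index is stable near its singular set, but it need not be minimizing there. Stability does not suffice for the proof of Lemma \ref{comp}, because near the singular set the competitors are not graphs over $M_1$ and $M_2$. Proposition \ref{minmax} does not cover every Almgren-Pitts hypersurface either, since the index of such a hypersurface might be smaller than the number of parameters. Whether Theorems \ref{generic} and \ref{prevalent} hold for all hypersurfaces of finite index remains open for $n+1\geq9$.
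\end{remark}

\end{document}
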